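\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calo}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\hO}{\widehat O}

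\title{Noetherian rings of invariants are finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Hilbert's proof of the finiteness theorem of invariant theory rests on the fact
that a positively graded algebra over a field is finitely generated as soon as
its ideal of elements of positive degree is finitely generated. For a linear
action of a group $G$ on a polynomial ring, it is therefore the same thing to ask
that the invariants should form a Noetherian ring and that they should form a
finitely generated algebra. Both properties hold when $G$ is reductive, and
Nagata \cite{Na} showed that both can fail when it is not.

Many rings of invariants have no such grading. Examples are the invariants of a
non-linear action on an affine variety, the kernel of a derivation, and the
coordinate rings of the affine charts from which a quotient of a projective
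variety is assembled. The same is true of the rings $L\cap R$ in Zariski's
version \cite{Za} of Hilbert's fourteenth problem, where $R$ is a normal affine
domain and $L$ is a subfield of its fraction field. Without a grading the two
finiteness conditions are different, since a Noetherian subalgebra of a
polynomial ring in two variables need not be finitely generated \cite{Ea}. We are
left with the following question.

\begin{quote}
\emph{Can a ring of invariants, or the ring of regular functions on a variety, be
Noetherian without being finitely generated?}
\end{quote}

Several criteria for the finite generation of a Noetherian subalgebra $A$ of a
finitely generated algebra $R$ are known. Those of Fogarty \cite{Fo,Fo2} and
Hashimoto \cite{Ha,Ha2} apply to geometric quotients and to pure subalgebras, and
they depend on the surjectivity of $\Spec R\to\Spec A$. For non-reductive groups
this surjectivity fails even in the simplest cases, such as the additive group
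acting on $SL(2;\CC)$ by translation. The criteria of Onoda \cite{On} do not need
surjectivity, but they assume a dimension formula at the primes of $A$, and at a
prime outside the image of $\Spec R$ this formula is the main thing to be proved.
Zariski \cite{Za} showed that $L\cap R$ is finitely generated when $L$ has
transcendence degree at most two, and the two finiteness conditions are compared
for open subsets of two-dimensional affine schemes in \cite{Br,EHKR}. We know of
no earlier answer to the question in general, even for actions of the additive
group on normal complex affine varieties.

We shall show that the answer is no. The result holds for every group, in every
characteristic, and without assuming that the variety is normal or reduced.
Moreover it holds at each prime separately. Let $R$ be a finitely generated
algebra over a field or over $\ZZ$, let $G$ be any group of automorphisms of this
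algebra, and let $\fp$ be a prime ideal of $A=R^G$. Then
\begin{equation}\label{eq:main}
A_\fp \mbox{ is Noetherian}\quad\Longleftrightarrow\quad
A_f \mbox{ is finitely generated for some } f\in A\setminus\fp .
\end{equation}
In particular \emph{$R^G$ is Noetherian if and only if it is finitely generated}.
The same statements hold for invariants of group schemes and of derivations, for
the rings $L\cap R$, and for the ring of global functions on any scheme of finite
type. All of these are cases of Theorem \ref{thm:main}. The open subset of
$\Spec A$ defined by the right hand side of (\ref{eq:main}) has been studied in
\cite{DeK,DuK,On}, and its projective analogue is the enveloping quotient of
\cite{DK}. Thus (\ref{eq:main}) identifies these sets with the sets of points
whose local rings are Noetherian.

The argument begins, following Nagata \cite{Na2}, by replacing the invariants
with the functions on an open subset $U$ of a normal affine variety $\Spec B$.
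For suitable $B$, a Noetherian local ring $A_\fp$ determines a formal subscheme
of $\Spec B$, and we have to exclude the possibility that this is a transcendental
subscheme of too small a dimension. Functions on the formal subscheme extend
uniquely across the complement of $U$, and so do functions on suitable
first-order thickenings of it. This forces the thickenings to split, from which
we deduce that the formal subscheme has no normal directions.

The paper is arranged as follows. $\S$2 recalls the commutative algebra that we
need, including Nagata's description of the rings $L\cap R$. $\S$3 proves
(\ref{eq:main}) for functions on an open subset of a normal affine scheme, and
$\S$4 deduces the general theorem. $\S$5 gives the consequences for quotients and
for some other rings.

\section{Subalgebras of finitely generated algebras}

\subsection{Conventions and standard results}

All rings are commutative. We work over a ground ring $\Lambda$ which is either
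a field, or an excellent ring satisfying the condition
\begin{equation}\tag{$*$}
[\kappa:\kappa^p]<\infty \mbox{ for each residue field $\kappa$ of $\Lambda$ of
characteristic $p>0$.}
\end{equation}
Thus $\Lambda$ may be $\ZZ$, or $\ZZ_p$, or any excellent $\QQ$-algebra. Unless
another ring is specified, algebras, subalgebras and finite generation of
algebras are understood over $\Lambda$. A finitely generated module will be
called finite, and $\kappa(\fp)$ denotes the residue field at a prime $\fp$.

We shall use the following facts, for which see \cite{Ma} and \cite[\S7.8]{EGA}.

\begin{enumerate}
\item[(F1)] The integral closure of a finitely generated domain in a finite
extension of its fraction field is a finite module. The completion of a local
ring of a finitely generated normal domain is a normal domain.

\item[(F2)] (Dimension formula.) If $B\subseteq C$ are finitely generated
domains, $P$ is a prime of $C$ and $\fq=P\cap B$, then
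$$\hgt P+\trdeg(\kappa(P)/\kappa(\fq))=\hgt\fq+\trdeg(\Frac C/\Frac B).$$

\item[(F3)] (Generic freeness, in the form of \cite[Lemma 8.1]{HR}.) Let $E$ be a
Noetherian domain, $C$ a finitely generated $E$-algebra and $M_0\subseteq C$ a
finite $E$-submodule. Then $(C/M_0)_b$ is a free $E_b$-module for some nonzero
$b\in E$.

\item[(F4)] (Artin--Tate \cite{AT}.) If a finitely generated algebra is a finite
module over a subalgebra $D$, then $D$ is finitely generated.
\end{enumerate}

\begin{defn}
An algebra $A$ is \emph{finitely generated at} $\fp\in\Spec A$ if $A_f$ is
finitely generated for some $f\in A\setminus\fp$.
\end{defn}

Such primes form an open subset of $\Spec A$. It is the whole of $\Spec A$ if and
only if $A$ is finitely generated, since an affine scheme which is locally of
finite type is of finite type.

The phenomenon which we have to rule out is shown by the following example, of a
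well known kind (cf.\ \cite{Ea}).

\begin{ex}\label{ex:eakin}
Embed $\CC[x,x^{-1},y]$ in $\CC((x))$ by $y\mapsto e^x$, and let
$$A=\CC[x,x^{-1},y]\cap\CC[[x]].$$
Then $A_x=\CC[x,x^{-1},y]$ and $A/xA=\CC$, and every nonzero element of $A$ has
the form $x^nu$ with $uA+xA=A$. A nonzero prime $P\neq xA$ contains such an
element $u$. It is then generated by $u$ together with finitely many elements
which generate $PA_x$. So all primes are finitely generated and $A$ is
Noetherian. However $A$ has transcendence degree two and has a maximal ideal of
height one, so it is not finitely generated. Its completion at $xA$ is the ring
of functions on the transcendental formal curve $y=e^x$.
\end{ex}

\subsection{Nagata's description of the rings $L\cap R$}

Let $A$ be an algebra which is an integrally closed domain. By a \emph{model} of
$A$ we mean a finitely generated normal subalgebra $B\subseteq A$ with
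$\Frac B=\Frac A$. By (F1), any model can be enlarged to a model containing a
given finite subset of $A$.

\begin{lemma}\label{lem:alg}
If $A$ has a model and $\fp\in\Spec A$, then $\kappa(\fp)$ is algebraic over
$\kappa(\fp\cap B)$ for all sufficiently large models $B$.
\end{lemma}

\begin{proof}
Fix a model $B_0$. By (F2) the transcendence degree of $\kappa(\fp\cap B)$ over
$\kappa(\fp\cap B_0)$ is at most $\hgt(\fp\cap B_0)$ for every model
$B\supseteq B_0$. The directed union of the fields $\kappa(\fp\cap B)$ is
$\kappa(\fp)$.
\end{proof}

The next result is essentially due to Nagata \cite{Na2}; see also \cite{Wi}. We
give the proof because we need it over $\Lambda$ and for several rings at once.

\begin{prop}\label{prop:nagata}
Let $R_1,\ldots,R_n$ be finitely generated normal domains, where $n\geq1$, and
let $D$ be an algebra embedded in each of them. Put $L=\Frac D$ and
$A=\bigcap_j(L\cap R_j)$. Then $A$ has a model $B$, and there is a nonempty open
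subset $U\subseteq\Spec B$, such that $A=\Gamma(U,\calo)$.
\end{prop}

\begin{proof}
The field $L$ is a subfield of the finitely generated field $\Frac R_1$, so $A$
has a model $B$. By (F3) there is a nonzero $b\in B$ such that every $(R_j)_b$ is
free, and hence faithfully flat, over $B_b$. Then $L\cap(R_j)_b=B_b$, so
$A_b=B_b$. This equality persists when $B$ is enlarged.

The ring $A$ is a Krull domain, defined by the valuation rings $L\cap(R_j)_P$,
where $P$ runs over the height one primes of the $R_j$. Let $\fp_1,\ldots,\fp_m$
be the height one primes of $A$ which contain $b$, so that
$$A=B_b\cap A_{\fp_1}\cap\cdots\cap A_{\fp_m}.$$
Put $\fq_i=\fp_i\cap B$. By Lemma \ref{lem:alg} we may assume that
$\kappa(\fp_i)$ is algebraic over $\kappa(\fq_i)$ for each $i$.

Each $A_{\fp_i}$ occurs in the defining family \cite[Theorem 12.3]{Ma}, say
$A_{\fp_i}=L\cap(R_j)_P$. In an extension of valued fields the transcendence
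degree of the residue fields is at most that of the fields. Hence
$$\trdeg(\kappa(P)/\kappa(\fq_i))=\trdeg(\kappa(P)/\kappa(\fp_i))
\leq\trdeg(\Frac R_j/L),$$
and (F2) gives $\hgt\fq_i\leq1$. As $b\in\fq_i$, the ring $B_{\fq_i}$ is a
discrete valuation ring, and so it equals $A_{\fp_i}$. Let $U$ be the complement
in $\Spec B$ of the irreducible components of $V(b)$ other than the $V(\fq_i)$.
Since $B$ is normal, $\Gamma(U,\calo)=B_b\cap\bigcap_iB_{\fq_i}=A$.
\end{proof}

\section{Functions on open subsets of normal affine schemes}

Throughout this section $B$ is a finitely generated normal domain with fraction
field $L$, and $I\subseteq B$ is a nonzero ideal. We put
$$U=\Spec B\setminus V(I),\qquad A=\Gamma(U,\calo).$$
For a $B$-algebra $C$ let $U_C$ be the inverse image of $U$ in $\Spec C$. We have
$A_g=B_g$ for all $g\in I$, so $U_C\to U$ is an isomorphism whenever
$B\subseteq C\subseteq A$. In particular we may replace $B$ by any larger model
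of $A$ without changing $U$ or $A$.

We fix a prime $\fp$ of $A$ such that the local ring
$$O=A_\fp$$
is \emph{Noetherian}. Let $\fm$ be its maximal ideal and $\hO$ its completion,
and write
$$\fq=\fp\cap B,\qquad k=\kappa(\fq),\qquad k'=\kappa(\fp),\qquad d=\dim B_\fq .$$
Since $\fm$ is finitely generated, we have $\fq O=\fm$ once $B$ is large enough.
We assume this from now on.

\subsection{The formal subscheme defined by a Noetherian point}

If $k'=k$ then the completion $\widehat B$ of $B_\fq$ maps onto $\hO$, so that
$\Spec\hO$ is a closed subscheme of $\Spec\widehat B$. At this stage, however, we
do not know that $k'$ is finitely generated over $k$, and we need a substitute
for $\widehat B$.

\begin{lemma}\label{lem:S}
There are a complete Noetherian local $B_\fq$-algebra $S$, with maximal ideal
$\fq S$, and a surjection of $B$-algebras $\pi:S\to\hO$, such that every
irreducible component of $\Spec S$ has dimension $d$. If $k'=k$ we can take $S$
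to be the domain $\widehat B$.
\end{lemma}

\begin{proof}
By (F1) the ring $\widehat B$ is a domain, and this gives the last statement. In
general write $\widehat B=C/\fa$, where $C$ is a complete regular local ring with
maximal ideal $\fm_C$ and $\fa$ is prime. By the theorem on Cohen factorisations
\cite[Theorem 1.1]{AFH}, the local homomorphism $C\to\hO$ factors as
$$C\to C'\to\hO ,$$
where $C'$ is a complete Noetherian local ring, the first map is flat and local,
$C'/\fm_CC'$ is regular, and the second map is surjective.

The image of $\fm_CC'$ is the maximal ideal of $\hO$. So a regular system of
parameters of $C'/\fm_CC'$ can be lifted to elements of the kernel of $C'\to\hO$.
The quotient of $C'$ by these elements is still flat over $C$
\cite[Corollary to Theorem 22.5]{Ma}. We may therefore assume that $\fm_CC'$ is
the maximal ideal of $C'$. Then $C'$ is regular and $\dim C'=\dim C$.

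Let $S=C'/\fa C'$. By flatness a minimal prime $P'$ over $\fa C'$ contracts to
$\fa$ and has the same height as $\fa$. Hence
$\dim C'/P'=\dim C-\hgt\fa=d$.
\end{proof}

\subsection{First-order thickenings}

Let us say that a $B$-algebra $C$ has the \emph{extension property} if the
restriction map $C\to\Gamma(U_C,\calo)$ is an isomorphism. In terms of local
cohomology this says that
\begin{equation}\label{eq:ext}
H^0_I(C)=H^1_I(C)=0.
\end{equation}
If $C$ has the extension property, then pulling back functions along $U_C\to U$
gives a homomorphism of $B$-algebras $A\to C$, which is natural in $C$.

The algebra $A$ has the extension property because $U_A=U$. Global sections on
the quasi-compact separated scheme $U_A$ commute with flat base change, and
$A\to O\to\hO$ is flat because $O$ is Noetherian. So $\hO$ has the extension
property too. The next proposition is the main step of the paper.

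\begin{prop}\label{prop:key}
Suppose that $\Omega_{k'/k}=0$, and let $J$ be the kernel of a surjection
$\pi:S\to\hO$ as in Lemma \ref{lem:S}. Then every minimal prime over $J$ is a
minimal prime of $S$. In particular $\dim O=d$.
\end{prop}

\begin{proof}
We first show that every $\hO$-linear map $\lambda:J/J^2\to\hO$ is zero. Let
$$T=\bigl(S/J^2\oplus\hO\bigr)\big/\{(j,-\lambda(j)):j\in J/J^2\},$$
with multiplication $(s,r)(s',r')=(ss',\pi(s)r'+\pi(s')r)$. This is an
$S$-algebra by means of $\iota(s)=(s,0)$. There is an exact sequence of
$S$-modules
\begin{equation}\label{eq:T}
0\to\hO\to T\stackrel{\rho}{\longrightarrow}\hO\to0,
\end{equation}
where $\rho(s,r)=\pi(s)$ and the kernel of $\rho$ has square zero. Thus $T$ is
local and finite over $S$, so it is a complete Noetherian local ring. For
$j\in J$ the element $\iota(j)$ is $\lambda(j)\in\hO=\ker\rho$.

By (\ref{eq:ext}) and the long exact sequence associated to (\ref{eq:T}), the
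$B$-algebra $T$ has the extension property. We obtain a homomorphism of
$B$-algebras $A\to T$ whose composition with $\rho$ is the natural map
$A\to\hO$. Since $\ker\rho$ is nilpotent, it extends to a local homomorphism
$O\to T$. On completion this gives a homomorphism of $B$-algebras
$$\sigma:\hO\to T\qquad\mbox{with}\qquad\rho\sigma={\rm id}.$$
Now $\iota$ and $\sigma\pi$ are two homomorphisms of $B$-algebras $S\to T$ which
agree modulo the square-zero ideal $\ker\rho$. Their difference is a $B$-linear
derivation
$$\delta=\iota-\sigma\pi:S\to\hO ,$$
and $\delta(j)=\lambda(j)$ for $j\in J$.

On the other hand $S/\fq S=k'$, so that
$$\Omega_{S/B}/\fq\,\Omega_{S/B}=\Omega_{k'/k}=0 .$$
The image $N$ of the linear map $\Omega_{S/B}\to\hO$ defined by $\delta$
therefore satisfies $N=\fq N$. As $N$ is a finite $S$-module, Nakayama's lemma
gives $N=0$. Hence $\delta=0$, and so $\lambda=0$.

We have shown that $\Hom_{\hO}(J/J^2,\hO)=0$. Let $P$ be a minimal prime over
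$J$. The ring $\hO_P$ is Artinian and local, so every nonzero finite module over
it has a nonzero linear map to $\hO_P$. Therefore $(J/J^2)_P=0$, and Nakayama's
lemma gives $J_P=0$. Thus $S_P=\hO_P$ is Artinian, which means that $P$ is a
minimal prime of $S$. Finally $\dim O=\dim S/J=d$ by Lemma \ref{lem:S}.
\end{proof}

\subsection{Finite generation at a Noetherian point}

The equality of dimensions allows us to control the residue field.

\begin{lemma}\label{lem:res}
If $\dim O=d$, then $k'$ is a finite extension of $k$.
\end{lemma}

\begin{proof}
If $d=0$ then $k=k'=L$. Otherwise let $x_1,\ldots,x_d$ be a system of parameters
of $B_\fq$. It is also a system of parameters of $O$, because $\fq O=\fm$ and
$\dim O=d$. Put
$$C=B_\fq[x_2/x_1,\ldots,x_d/x_1],\qquad C'=O[x_2/x_1,\ldots,x_d/x_1].$$
Systems of parameters are analytically independent \cite[Theorem 14.5]{Ma}. So
$$C/\fq C=k[t_2,\ldots,t_d]\qquad\mbox{and}\qquad C'/\fm C'=k'[t_2,\ldots,t_d]$$
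are polynomial rings in the classes $t_i$ of the $x_i/x_1$. The prime $\fq C$ is
the radical of $x_1C$, and hence has height one. Thus $C_{\fq C}$ is a
one-dimensional Noetherian local domain with fraction field $L$, and it is
dominated by the subring $C'_{\fm C'}$ of $L$. By the Krull--Akizuki theorem
\cite[Theorem 11.7]{Ma} the extension of residue fields
$k(t_2,\ldots,t_d)\subseteq k'(t_2,\ldots,t_d)$ is finite. Hence so is
$k\subseteq k'$.
\end{proof}

We can now put these results together.

\begin{theorem}\label{thm:local}
Let $B$ be a finitely generated normal domain, let $U\subseteq\Spec B$ be a
nonempty open subset, and let $A=\Gamma(U,\calo)$. If $\fp\in\Spec A$ and $A_\fp$
is Noetherian, then $A$ is finitely generated at $\fp$.
\end{theorem}

\begin{proof}
We may assume that $\Lambda$ satisfies $(*)$. Indeed if $\Lambda$ is a field,
then $B$ and $U$ are obtained by base change from a normal domain $B_0$ and an
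open subset $U_0\subseteq\Spec B_0$ defined over a finitely generated subfield
$\Lambda_0$, which does satisfy $(*)$. With $A_0=\Gamma(U_0,\calo)$ we have
$A=A_0\otimes_{\Lambda_0}\Lambda$. So $A_\fp$ is faithfully flat over the local
ring of $A_0$ at $\fp\cap A_0$, and the latter is Noetherian. The theorem for
$A_0$ then implies the theorem for $A$.

We keep the notation of this section. By Lemma \ref{lem:alg} we can enlarge $B$
so that $k'$ is algebraic over $k$. In characteristic zero this gives
$\Omega_{k'/k}=0$. If $k$ has characteristic $p$, then $[k:k^p]$ is finite by
$(*)$. This degree is unchanged by finite extensions of $k$, and it follows that
$[k':k'^p]\leq[k:k^p]$. We can therefore enlarge $B$ again so that $k$ contains a
basis of $k'$ over $k'^p$, and then $\Omega_{k'/k}=0$ in this case too.

Proposition \ref{prop:key} and Lemma \ref{lem:res} now show that $k'$ is finite
over $k$. Enlarge $B$ once more, so that $k'=k$, and apply Proposition
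\ref{prop:key} with $S=\widehat B$. As $\widehat B$ is a domain we find that
$J=0$; that is, $\widehat B\cong\hO$. If $a,b\in B$ and $a/b\in O$, then
$$a\in b\widehat B\cap B_\fq=bB_\fq$$
by faithful flatness. Hence $O=B_\fq$, and in particular $A\subseteq B_\fq$.

Only finitely many height one primes of $B$ contain $I$. Choose
$f\in B\setminus\fq$ lying in each of these which is not contained in $\fq$. A
height one prime $\fd$ of $B$ with $f\notin\fd$ either lies in $U$ or is
contained in $\fq$, and in both cases $A\subseteq B_\fd$. Since $B$ is normal we
get $A\subseteq B_f$. Thus $A_f=B_f$ is finitely generated.
\end{proof}

\begin{rem}
The passage from the equality of dimensions to the equality $O=B_\fq$ is a form
of Zariski's main theorem, which is used for the same purpose in \cite{On}. The
new point is that the extension property implies the equality of dimensions.
Condition $(*)$ was used only to arrange that $\Omega_{k'/k}=0$. We do not know
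whether it can be omitted for a general excellent ground ring.
\end{rem}

\section{General rings of invariants}

\subsection{Almost saturated subalgebras}

If $\Sigma$ is a multiplicative subset of a ring, the \emph{$\Sigma$-torsion} of
a module consists of the elements annihilated by some member of $\Sigma$. The
only property of rings of invariants that we shall need is the following.

\begin{defn}
A subalgebra $A$ of a finitely generated algebra $R$ is \emph{almost saturated}
if, for every multiplicative subset $\Sigma\subseteq A$, the $\Sigma$-torsion of
the $A$-module $R/A$ is annihilated by a single element of $\Sigma$.
\end{defn}

\begin{ex}\label{ex:kernel}
Suppose that $R'$ is a finitely generated algebra with an algebra homomorphism
$A\to R'$, and that $A$ is the common kernel of a family of $A$-linear maps
$R\to R'$. The family may be infinite. The $\Sigma$-torsion of $R'$ is an ideal
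of a Noetherian ring, so it is annihilated by some $s\in\Sigma$. As $R/A$ embeds
in a product of copies of $R'$, its $\Sigma$-torsion is also annihilated by $s$.
Thus $A$ is almost saturated. This applies in particular to

(i) the invariants of any group $G$ of algebra automorphisms of $R$, using the
maps $g-1:R\to R$ for $g\in G$;

(ii) the common kernel of any set of $\Lambda$-linear derivations of $R$;

(iii) the invariants of an affine group scheme $G$ of finite type over $\Lambda$,
using the difference of the two natural maps $R\to R\otimes_\Lambda\calo(G)$.
\end{ex}

\begin{ex}\label{ex:field}
Let $R$ be a finitely generated domain, and let $L$ be a subfield of $\Frac R$
containing the image of $\Lambda$. Then $A=L\cap R$ is almost saturated, since
$R/A$ is a torsion-free $A$-module.
\end{ex}

In Example \ref{ex:eakin}, by contrast, each element of $A_x/A$ is annihilated by
a power of $x$, but no single power annihilates them all.

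\subsection{Comparison with a normal ring}

We next compare an arbitrary subdomain of a finitely generated algebra with a
ring of the kind considered in $\S$3. The ambient algebra may have nilpotent
elements and embedded primes.

\begin{lemma}\label{lem:compare}
Let $D$ be a domain which is a subalgebra of a finitely generated algebra $R$,
and let $L=\Frac D$. There are a ring $D\subseteq D'\subseteq L$ and a nonzero
element $c\in D$ such that

(i) $D'=\Gamma(U,\calo)$ for a nonempty open subset $U$ of the spectrum of a
finitely generated normal domain;

(ii) for every $x\in D'$, the element $cx$ of $L\subseteq R\otimes_DL$ lies in
the image of $R$.
\end{lemma}

\begin{proof}
Take a primary decomposition of the zero ideal of $R$. Let $\fa_1,\ldots,\fa_n$
be the components whose radicals $P_i$ satisfy $P_i\cap D=0$. Each of the other
components contains a nonzero element of $D$. It follows that $n\geq1$, and that
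$R\otimes_DL$ embeds in the Artinian $L$-algebra
$$Q=\prod_{i=1}^n(R/\fa_i)_{P_i}.$$
The residue fields of $Q$ are finitely generated over $L$. So there is a finite
purely inseparable extension $L'$ of $L$ such that the residue fields of
$Q'=Q\otimes_LL'$ are separable over $L'$ \cite[4.6.6]{EGA}. Separable field
extensions are formally smooth \cite[Theorem 26.9]{Ma}, and hence the map
$Q'\to Q'_{\rm red}$ has a section
$$s:Q'_{\rm red}\to Q'$$
which is a homomorphism of $L'$-algebras.

Let $\widetilde R$ be the integral closure of the image of $R$ in $Q'_{\rm red}$.
By (F1) it is a finite product of finitely generated normal domains, each of
which contains $D$. The ring $D'=L\cap\widetilde R$ therefore satisfies (i), by
Proposition \ref{prop:nagata}.

Let $\overline R$ be the image of $R$ in $Q'$. The finitely generated algebra
$s(\widetilde R)$ consists of elements which are integral over $\overline R$,
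since integrality can be tested modulo nilpotents. So the subring $N$ of $Q'$
generated by $\overline R$ and $s(\widetilde R)$ is a finite $R$-module. It
contains $D'$, because $s$ is the identity on $L$. The
$(D\setminus\{0\})$-torsion of $N/\overline R$ is a finite $R$-module, and is
therefore annihilated by some nonzero $c\in D$. The class of any $x\in D'$ lies
in this torsion, so $cx\in\overline R$. This proves (ii).
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a field, or an excellent ring satisfying $(*)$, and let $A$ be
an almost saturated subalgebra of a finitely generated $\Lambda$-algebra $R$.

(i) If $\fp\in\Spec A$, then $A_\fp$ is Noetherian if and only if $A$ is finitely
generated at $\fp$.

(ii) The following are equivalent: $A$ is finitely generated; $A$ is Noetherian;
$A_\fm$ is Noetherian for every maximal ideal $\fm$ of $A$.
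\end{theorem}

\begin{proof}
Part (ii) follows from (i), and one implication in (i) is clear. Suppose then
that $A_\fp$ is Noetherian. In what follows a subscript $\fp$ always denotes
localisation at $A\setminus\fp$, and $f$ denotes an element of $A\setminus\fp$,
which we replace by a multiple whenever necessary.

\medskip\noindent
\emph{Step 1. If $\fr\subseteq\fp$ is a minimal prime of $A$ and $D=A/\fr$, then
$D_f$ is finitely generated for some $f$.}

As $A_\fp$ is Noetherian, there is an element $a\in A$ whose annihilator in
$A_\fp$ is $\fr A_\fp$. After multiplying $a$ by an element of $A\setminus\fp$
which annihilates the $(A\setminus\fp)$-torsion of $R$, we have $\Ann_A(a)=\fr$.
Thus $D$ is a subalgebra of $R_1=R/\Ann_R(a)$. Multiplication by $a$ identifies
$R_1/D$ with $aR/aA$, and so gives an exact sequence
$$0\to(aR\cap A)/aA\to R_1/D\to R/A .$$
Localise this sequence at $\fp$, and consider torsion with respect to
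$\Sigma=A\setminus\fr$. The first term becomes a finite $A_\fp$-module, so its
$\Sigma$-torsion is annihilated by an element of $\Sigma$. The same holds for the
last term because $A$ is almost saturated. Hence the $\Sigma$-torsion of
$(R_1/D)_\fp$ is annihilated by some nonzero $c'\in D$.

Apply Lemma \ref{lem:compare} to $D\subseteq R_1$, obtaining $D'$ and $c$. If
$x\in D'$, then $cx$ is the image of some $r\in R_1$, and the class of $r$ in
$R_1/D$ is $\Sigma$-torsion. It follows that $c'cx\in D_\fp$. Thus
$$D'_\fp\subseteq(c'c)^{-1}D_\fp ,$$
so $D'_\fp$ is a finite $D_\fp$-module, and in particular a Noetherian ring.

By Theorem \ref{thm:local}, $D'$ is finitely generated at every prime which is
disjoint from the image of $A\setminus\fp$. So an ideal defining the closed set
of primes at which $D'$ is not finitely generated must meet that image. This
shows that $D'_f$ is finitely generated for some $f$. Its generators are integral
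over $D_\fp$. After changing $f$ we may therefore assume that $D'_f$ is a finite
$D_f$-module, and then $D_f$ is finitely generated by (F4).

\medskip\noindent
\emph{Step 2. Let $P$ be a prime of $R$, let $E=A/(P\cap A)$, and let
$M\subseteq R/P$ be an $A$-submodule such that $M_\fp$ is finite over $A_\fp$.
Then for some $f$ the algebra $E_f$ is finitely generated and $M_f$ is a finite
$E_f$-module.}

If $P\cap A\not\subseteq\fp$, we can choose $f$ so that $E_f$ and $M_f$ are zero.
Otherwise $P\cap A$ contains a minimal prime $\fr\subseteq\fp$. By Step 1, after
inverting some $f$ we may assume that $E$ is a finitely generated domain.

Choose a finite submodule $M_0\subseteq M$ with $(M_0)_\fp=M_\fp$. Then $M/M_0$
is a torsion $E$-submodule of $(R/P)/M_0$. So by (F3) there is a nonzero $b\in E$
such that each element of $M/M_0$ is annihilated by a power of $b$. Let
$K\subseteq M/M_0$ be the submodule annihilated by $b$ itself. As $R/P$ is a
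domain, multiplication by $b$ on representatives embeds $K$ in $M_0/bM_0$. Thus
$K$ is a finite $E$-module with $K_\fp=0$, and so $K_f=0$ for some $f$. Then $b$
acts on $(M/M_0)_f$ both injectively and locally nilpotently. Hence
$M_f=(M_0)_f$.

\medskip\noindent
\emph{Step 3. $A_f$ is finitely generated for some $f$.}

Choose ideals $0=I_0\subset I_1\subset\cdots\subset I_n=R$ with
$I_i/I_{i-1}\cong R/P_i$ for primes $P_i$ of $R$, and put
$$M_i=(A\cap I_i)/(A\cap I_{i-1}),\qquad E_i=A/(P_i\cap A).$$
Each $M_i$ embeds in $R/P_i$, and $(M_i)_\fp$ is finite because $A_\fp$ is
Noetherian. By Step 2 there is an $f$ such that every $(E_i)_f$ is finitely
generated and every $(M_i)_f$ is a finite $(E_i)_f$-module. Let $C\subseteq A_f$
be a finitely generated subalgebra which maps onto all the $(E_i)_f$. Then $A_f$
has a finite filtration whose quotients are finite $C$-modules. So $A_f$ is a
finite $C$-module, and is a finitely generated algebra.
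\end{proof}

\section{Quotients and rings of functions}

\subsection{Affine quotients}

From Examples \ref{ex:kernel} and \ref{ex:field} we obtain the statements about
invariants made in the introduction.

\begin{corollary}\label{cor:inv}
Let $R$ be a finitely generated algebra. Let $A\subseteq R$ be the ring of
invariants of a group of automorphisms, of a set of derivations, or of an affine
group scheme of finite type; or let $R$ be a domain and $A=L\cap R$ as in Example
\ref{ex:field}. Then $A$ is Noetherian if and only if it is finitely generated.
The primes $\fp$ for which $A_\fp$ is Noetherian form an open subscheme of
$\Spec A$ which is locally of finite type over $\Lambda$.
\end{corollary}

In particular every counterexample to Hilbert's fourteenth problem, or to
Zariski's version of it, has a local ring which is not Noetherian. The ring of
Example \ref{ex:eakin} is not the ring of invariants of any group acting on any
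finitely generated $\CC$-algebra.

\subsection{Global functions and general quotients}

Let $u,v:X_1\to X_0$ be two morphisms of schemes of finite type over $\Lambda$,
and let
$$A=\{h\in\Gamma(X_0,\calo):u^*h=v^*h\}.$$
Let $V=\Spec R$ be the disjoint union of the members of a finite affine open
cover of $X_0$. In the same way, let $\Spec R'$ be obtained from a finite affine
open cover of
$$(V\times_{X_0}V)\ \sqcup\ (V\times_{X_0,u}X_1\times_{v,X_0}V).$$
The two projections to $V$ give two homomorphisms $R\to R'$, and $A$ is the
kernel of their difference, which is $A$-linear. So $A$ is almost saturated in
$R$ by Example \ref{ex:kernel}. Taking $X_1$ to be empty gives the following.

\begin{corollary}\label{cor:scheme}
If $X$ is a scheme of finite type over $\Lambda$, then $\Gamma(X,\calo_X)$ is
Noetherian if and only if it is a finitely generated $\Lambda$-algebra.
\end{corollary}

The next statement should be compared with the theorems on geometric quotients in
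\cite{Fo,Ha}. We do not assume that $\phi$ is surjective, and we assume nothing
about its fibres.

\begin{corollary}\label{cor:quot}
Let a group scheme $G$ of finite type over $\Lambda$ act on a scheme $X$ of
finite type over $\Lambda$. Let $\phi:X\to Y$ be a $G$-invariant morphism of
$\Lambda$-schemes with $\calo_Y=(\phi_*\calo_X)^G$. Then a point $y\in Y$ has a
neighbourhood of finite type over $\Lambda$ if and only if $\calo_{Y,y}$ is
Noetherian. In particular, if $Y$ is Noetherian then it is of finite type.
\end{corollary}

\begin{proof}
For an affine open subset $W\subseteq Y$, the ring $\calo(W)$ has the form
described above, with $X_0=\phi^{-1}(W)$ and $X_1=G\times X_0$. Apply Theorem
\ref{thm:main}.
\end{proof}

For example, let a linear algebraic group $H$ act linearly on a complex
projective variety $X$ with respect to an ample line bundle $\mathcal L$, and put
$A=\bigoplus_{n\geq0}H^0(X,\mathcal L^{\otimes n})^H$. The scheme $\Proj A$ is
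covered by the open subsets $\Spec\calo(X_f)^H$, where $f$ runs over the
homogeneous invariants of positive degree. The enveloping quotient $X/\!/H$,
introduced for unipotent groups in \cite{DK}, is the union of those for which
$\calo(X_f)^H$ is finitely generated. Any localisation of $\calo(X_f)^H$ at one
element is of the form $\calo(X_{fg})^H$. So Corollary \ref{cor:inv} gives a
description of this quotient which does not mention finite generation.

\begin{corollary}
The enveloping quotient $X/\!/H$ is the set of points of $\Proj A$ whose local
rings are Noetherian.
\end{corollary}

\subsection{Intersections of subalgebras}

Finally let $R_1,\ldots,R_n$ be finitely generated subalgebras of some algebra,
and let $R'$ be the subalgebra which they generate. Their intersection, embedded
diagonally in $R=R_1\times\cdots\times R_n$, is the common kernel of the maps
$R\to R'$ given by $(r_1,\ldots,r_n)\mapsto r_i-r_1$. Example \ref{ex:kernel}
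applies once more.

\begin{corollary}
An intersection of finitely many finitely generated subalgebras of a
$\Lambda$-algebra is Noetherian if and only if it is finitely generated.
\end{corollary}

\begin{ex}
An upper cluster algebra of geometric type whose exchange matrix has full rank is
an intersection of finitely many Laurent polynomial rings over $\ZZ$ \cite{BFZ}.
It is therefore Noetherian if and only if it is finitely generated.
\end{ex}

\end{document}
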